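\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\I}{\mathcal{I}}

\title[A Restriction beyond Hodge Theory]{A Restriction on the Real Homotopy Type of K\"ahler Manifolds beyond Hodge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a new restriction on the intersection form of a smooth projective variety of dimension at least three. It involves only classes of degree two and does not follow from the Hodge--Riemann relations. As an application, we construct simply connected formal symplectic manifolds, in every even dimension at least six, whose cohomology algebra has a Hodge structure polarized by the symplectic class, but which do not have the real homotopy type of a compact K\"ahler manifold. We also find a nonempty open set of cubic forms which satisfy the Hodge--Riemann relations and are not cup forms of compact K\"ahler threefolds, whatever the third Betti number. The main ingredient is the orthogonality theorem of Boucksom, Demailly, P\u{a}un and Peternell.
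\end{abstract}

\maketitle

\section{Introduction}

Since Thurston's example \cite{thurston}, the difference between symplectic and K\"ahler manifolds has been measured by the topological consequences of Hodge theory. For a compact K\"ahler manifold $X$ of complex dimension $n$, the consequences that concern the real homotopy type are the following.
\begin{enumerate}[\hspace{0.6cm}(a)]
\item Formality: The real homotopy type of $X$ is determined by the algebra $H^*(X;\R)$ (\cite{DGMS}).
\item Hodge Structure: Each $H^j(X;\R)$ has a Hodge structure of weight $j$, and these are compatible with the cup product. In particular, the odd Betti numbers are even.
\item Hard Lefschetz Property: For some class $\omega$ of type $(1,1)$, all the maps $\omega^j\colon H^{n-j}(X;\R)\to H^{n+j}(X;\R)$ are bijective.
\item Hodge--Riemann Relations: The class $\omega$ polarizes the primitive cohomology.
\end{enumerate}
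When (b), (c) and (d) hold, we say that the cohomology algebra has a \emph{Hodge structure polarized by $\omega$}. Voisin \cite{voisin} showed that this condition is much stronger than the hard Lefschetz property together with the parity of the Betti numbers.

Many nonk\"ahler manifolds pass some of these tests. The simply connected complex and symplectic $6$-manifold of \cite{BFM} is formal but violates (c). Qin and Wang \cite{QW} constructed complex and symplectic Calabi--Yau $6$-manifolds which are formal, satisfy (c) and have even odd Betti numbers, and which remain nonk\"ahler after multiplication by any space. Their obstruction comes from local systems, so it says nothing about simply connected manifolds. They end by asking whether such examples can also have the real homotopy type of a K\"ahler manifold. Behind this lies a basic problem: do (a)--(d) account for all restrictions on the multiplicative structure of that real homotopy type?

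The first test case is that of a closed simply connected $6$-manifold $M$. Its real homotopy type is determined by $b_3(M)$ and the \emph{cup form} $F(x)=x^3$ on $H^2(M;\R)$. Call a class $\omega$ \emph{Lorentzian} for $F$ if $F(\omega)>0$ and the quadratic form $F(\omega,\cdot,\cdot)$ has signature $(1,b_2-1)$. If there is a Lorentzian class, then (a)--(d) all hold (Lemma \ref{lemma_HR}). The problem of which cubic forms come from K\"ahler threefolds was studied by Okonek and Van de Ven \cite{OV}. Restrictions beyond Hodge theory are known when one also prescribes $b_3$ or the Pontryagin class (see \cite{OV} and \cite{ST}). We know of no earlier one on the cup form alone. In this paper we prove such a restriction, and show that symplectic manifolds can violate it.

\begin{theorem}\label{theorem_main}
For each integer $d\geq2$ there is a closed symplectic $6$-manifold $M_d$ (constructed in Proposition \ref{prop_M}) with the following properties.
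\begin{enumerate}
\item It is simply connected, $b_2(M_d)=7$, and $b_3(M_d)\to\infty$ as $d\to\infty$.
\item It is formal.
\item Its cohomology algebra has a Hodge structure polarized by the class of the symplectic form.
\item No compact K\"ahler threefold, with any Betti numbers, has a real cup form isomorphic to that of $M_d$.
\item For every $k\geq0$, the product $M_d\times\CP^k$ does not have the real homotopy type of a compact K\"ahler manifold.
\item For every topological space $Y$, the product $M_d\times Y$ is not homotopy equivalent to a smooth projective variety.
\end{enumerate}
\end{theorem}

The products $M_d\times\CP^k$ are simply connected and symplectic, and they inherit (2) and (3). Thus (a)--(d) fail to characterize K\"ahler real homotopy types among simply connected symplectic manifolds in every even dimension at least $6$. By (4), adding copies of $S^3\times S^3$ to $M_d$ does not remove the obstruction. We do not claim that $M_d$ is complex or Calabi--Yau, and (6) is proved only for projective varieties.

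The excluded forms are not isolated. They fill an open set, and they come arbitrarily close to a form of geometric origin. Recall that if $E$ is an elliptic curve without complex multiplication, then the intersection form on the real N\'eron--Severi space of $E^3$ is a multiple of the determinant of symmetric $3\times3$ matrices.

\begin{theorem}\label{theorem_open}
On the space of real symmetric $3\times3$ matrices, let
\[
F_c(x)=\det x+c\,(\tr x)^3 .
\]
For every $c>0$, the identity matrix is Lorentzian for $F_c$, but $F_c$ is not the cup form of a compact K\"ahler threefold. The same two statements hold for every nonsingular cubic form sufficiently close to $F_c$.
\end{theorem}

By Wall's theorem \cite{wall}, each rational form in this open set is, up to scale, the cup form of simply connected $6$-manifolds with any prescribed even $b_3$.

Now we state the restriction itself. Let $X$ be a smooth projective variety of dimension $n\geq3$. Let $N(X)\subseteq H^2(X;\R)$ be the real span of the divisor classes, and let $\omega$ be an ample class in $H^2(X;\Q)$. On $N(X)$ define
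\[
\Phi(x,y,z)=x\cdot y\cdot z\cdot\omega^{n-3},
\]
and put
\begin{align*}
\I&=\{\alpha \mid \Phi(\alpha,\omega,\omega)>0,\ \Phi(\alpha,\cdot,\cdot)\text{ has at most one positive eigenvalue}\},\\
\I_+&=\{\alpha\in\I\mid \Phi(\alpha,\alpha,\omega)\geq0\}.
\end{align*}
These two cones depend only on $\Phi$ and $\omega$. By the Hodge index theorem, $\omega\in\I_+$.

\begin{theorem}\label{theorem_restriction}
Let $D_s$ ($0\leq s\leq1$) be a path in $N(X)$ with $D_0=\omega$. Suppose that $\Phi(\alpha,D_s,D_s)>0$ for all $s$ and all $\alpha\in\I_+$. Then $D_1$ lies in the interior of the convex hull of $\I$.
\end{theorem}

Here is a numerical consequence. Rescale $\Phi$ so that $\Phi(\omega,\omega,\omega)=1$. On the primitive space $\{y\mid\Phi(\omega,\omega,y)=0\}$ we have the inner product $\langle y,z\rangle=-\Phi(\omega,y,z)$. Let $C$ be the restriction of $\Phi$ to this space, and let $\|C\|$ be the maximum of $|C(x,y,z)|$ over unit vectors. When $\dim N(X)\geq3$, define
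\[
\lambda=\min_{|y|=1}\ \max_{|z|=1,\ z\perp y}C(y,z,z).
\]

\begin{cor}\label{cor_inequality}
If $\lambda>0$, then $\lambda^3\leq3\lambda+\|C\|$.
\end{cor}

For a threefold, the Hodge--Riemann relations put no condition on $C$. The inequality, on the other hand, fails for all large multiples of any $C$ with $\lambda>0$.

The idea of Theorem \ref{theorem_restriction} is to bound the cone of effective divisors on a threefold from both sides, using only the cubic form. Every prime divisor lies in $\I$, by the Hodge index theorem on the divisor. This is the upper bound. The lower bound comes from the orthogonality theorem of \cite{BDPP}, which shows that a path leaving the effective cone must meet a class $D$ with $\alpha\cdot D^2\leq0$ for some $\alpha\in\I_+$. For many cubic forms the two bounds are incompatible.

The manifold $M_d$ is a symplectic sum of two projective threefolds along a surface. The gluing map is a symplectomorphism which permutes three exceptional classes and cannot be made holomorphic. The cup form of $M_d$ then looks like that of a threefold with divisors contracted to a point, but none of the possible classes of such divisors satisfies the Hodge index theorem.

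We point out the sources of some ideas. The interplay between the Hessian of the cup form and the Hodge index theorem on divisors has been used by Wilson in his work on Calabi--Yau threefolds (e.g.\ \cite{wilson}). Lemma \ref{lemma_split} is a variant of Voisin's results on tensor products of cohomology algebras \cite{voisin}. Twisted gluings of projective threefolds along a surface, by holomorphic automorphisms, were used by Hashimoto and Sano \cite{HS}.

The paper is organized as follows. Section \ref{section_cubic} collects facts on cubic forms and describes the building block of $M_d$. In Section \ref{section_main} we construct $M_d$ and prove Theorem \ref{theorem_main}. Theorem \ref{theorem_open} and Corollary \ref{cor_inequality} are proved in Section \ref{section_open}, and Theorem \ref{theorem_restriction} in Section \ref{section_cone}.

\section{Cubic Forms and Blowups}\label{section_cubic}

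We identify a cubic form $F$ with its symmetric trilinear form, so that $F(x)=F(x,x,x)$. We will often use two elementary facts about a symmetric bilinear form $Q$ with at most one positive eigenvalue. If $Q(\omega,\omega)>0$, then
\begin{equation}\label{eq_CS}
Q(x,x)\,Q(\omega,\omega)\leq Q(x,\omega)^2\quad\text{for all }x.
\end{equation}
Moreover, $Q(x,y)\geq0$ for any two vectors $x,y$ in the \emph{forward cone} $\{x\mid Q(x,x)\geq0,\ Q(x,\omega)\geq0\}$.

\begin{lemma}\label{lemma_HR}
Let $M$ be a closed oriented simply connected $6$-manifold, and let $\omega$ be a Lorentzian class for its cup form. Then $M$ is formal, and $H^*(M;\R)$ has a Hodge structure polarized by $\omega$.
\end{lemma}
\begin{proof}
Formality holds for all closed simply connected manifolds of dimension at most $6$ (\cite{miller}). Give $H^{2j}$ the type $(j,j)$. Give the symplectic vector space $H^3$ any Hodge structure of weight $3$ polarized by the cup product. Since $H^1=H^5=0$, these structures are compatible with all products. The remaining conditions in (c) and (d) say exactly that $\omega$ is Lorentzian.
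\end{proof}

A real Hodge structure of weight two on a vector space $V$ is the same as an action of $S^1$ whose weights on $V\otimes\C$ belong to $\{0,\pm2\}$. For a compact K\"ahler manifold of dimension $n$, this action on $H^2$ preserves the form $x\mapsto x^n$.

\begin{lemma}\label{lemma_circle}
Let $F$ be a cubic form on $V$. Suppose the singular locus of $\{F=0\}\subset\mathbb{P}(V\otimes\C)$ contains no line, and $F(\sigma,\cdot,\cdot)$ has rank at least $3$ at each singular point $\sigma$. Then any Hodge structure of weight two on $V$ whose circle action preserves $F$ is of type $(1,1)$.
\end{lemma}
\begin{proof}
The form $F$ vanishes on three weight vectors unless their weights add up to zero. Let $\sigma\in V^{2,0}$ be nonzero. Then $F(\sigma,\sigma,\cdot)=0$. Hence $\mathbb{P}(V^{2,0})$ lies in the singular locus, and $\dim V^{2,0}=1$. Also $F(\sigma,\cdot,\cdot)$ only pairs $V^{0,2}$ with $V^{1,1}$, so its rank is at most $2$. This is a contradiction.
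\end{proof}

Next we introduce the form that will be the cup form of $M_d$. Indices $j$ are read modulo $3$.

\begin{defn}\label{defn_F}
Let $V=\R^7$ with coordinates $h,a_1,a_2,a_3,y_1,y_2,y_3$, and let $L_j=a_j+a_{j+1}$. Define
\[
F=2h^3+G,\qquad G=-2\sum_j a_j^3-3\sum_jL_jy_j^2 .
\]
\end{defn}

\begin{lemma}\label{lemma_halfspace}
If $F(\alpha,\cdot,\cdot)$ has at most one positive eigenvalue, then $L_j(\alpha)\geq0$ for all $j$, and $G(\alpha)\leq0$.
\end{lemma}
\begin{proof}
Let $v$ be the vector with $a_j=s$, $a_{j+1}=-s$, $y_j=r$ and all other coordinates zero. Then
\[
F(\alpha,v,v)=-L_j(\alpha)\,(2s^2+r^2).
\]
If $L_j(\alpha)<0$, this gives a positive definite plane. The second claim follows from the identity $G=-\sum_jL_j\,(a_j^2-a_ja_{j+1}+a_{j+1}^2+3y_j^2)$.
\end{proof}

\begin{lemma}\label{lemma_singular}
The cubic $\{F=0\}\subset\CP^6$ has finitely many singular points, and $F(\sigma,\cdot,\cdot)$ has rank at least $3$ at each of them. In particular $F$ is irreducible, and $F(x,\cdot,\cdot)\neq0$ for $x\neq0$.
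\end{lemma}
\begin{proof}
The singular points are given by
\[
h=0,\qquad L_jy_j=0,\qquad 2a_j^2+y_j^2+y_{j-1}^2=0\qquad(j=1,2,3).
\]
A nonzero solution has some $y_j\neq0$, say $y_1\neq0$. Then $a_2=-a_1$, and the quadratic equations for $j=1,2$ give $y_2^2=y_3^2$. If $y_2\neq0$, then all $L_j$ vanish, so all $a_j$ vanish and $y_2^2+y_3^2=0$, which is impossible. Therefore $y_2=y_3=a_3=0$ and $y_1^2=-2a_1^2$. This leaves two points. At either one, the restriction of $F(\sigma,\cdot,\cdot)$ to the coordinates $a_1,y_2,y_3$ is diagonal, with nonzero entries $-2a_1$, $a_1$, $-a_1$.
\end{proof}

We now describe the building block. Blow up three non-collinear points $p_1,p_2,p_3$ of $\CP^3$, and then blow up a line $\Gamma_j$ in each of the three exceptional planes. Call the result $P$. Let $H$ be the pullback of the hyperplane class, $E_j$ the pullback of the exceptional plane over $p_j$, and $T_j$ the exceptional divisor over $\Gamma_j$. We identify $H^2(P;\R)$ with $V$ by
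\[
x=hH-\sum_ja_jE_j-\sum_jy_jT_j .
\]
The line $\Gamma_j$ has normal bundle $\mathcal{O}(1)\oplus\mathcal{O}(-1)$ and has degree $-1$ on its exceptional plane. Thus the cup form of $P$ is
\begin{equation}\label{eq_FP}
F_P=h^3-\sum_j(a_j^3+3a_jy_j^2).
\end{equation}
Fix an integral ample class $A$ on $P$ with $a_1=a_2=a_3$ and $y_1=y_2=y_3$. One obtains such a class by taking $h\gg a_j\gg y_j>0$.

For $d\geq2$ the linear system $|dH-\sum E_j|$ on $P$ has no base points. Let $S$ be a general member. It is obtained from a smooth surface $S_0\subset\CP^3$ of degree $d$ by blowing up $p_1,p_2,p_3$, and then one point $q_j$ on the exceptional curve over each $p_j$. In particular, $S$ is simply connected. The classes $H|_S$, $e_j=E_j|_S$ and $t_j=T_j|_S$ are linearly independent. The normal bundle of $S$ has class $\nu=dH|_S-\sum e_j$.

\begin{lemma}\label{lemma_twist}
Let $\eta_1,\eta_2$ be K\"ahler forms on $S$ in the class $A|_S$. There is a symplectomorphism $\varphi\colon(S,\eta_1)\to(S,\eta_2)$ such that
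\[
\varphi^*(H|_S)=H|_S,\qquad\varphi^*e_j=e_{j+1},\qquad\varphi^*t_j=t_j .
\]
\end{lemma}
\begin{proof}
Ordered sequences of six point blowups of $S_0$ form a smooth projective family over a smooth connected base. This family is built inductively: given a family $\mathcal{S}\to\mathcal{C}$, the next one is the blowup of the diagonal in $\mathcal{S}\times_{\mathcal{C}}\mathcal{S}$, with base $\mathcal{S}$. The total transforms $\epsilon_1,\dots,\epsilon_6$ of the exceptional curves are restrictions of line bundles on the total space. Let $h,a,y$ be the coordinates of $A$. The locus in the base where
\[
hH-a(\epsilon_1+\epsilon_2+\epsilon_3)-y(\epsilon_4+\epsilon_5+\epsilon_6)
\]
is ample is Zariski open, hence connected. It contains the two sequences
\[
(p_1,p_2,p_3,q_1,q_2,q_3)\quad\text{and}\quad(p_3,p_1,p_2,q_1,q_2,q_3),
\]
since both give the surface $S$ with the class $A|_S$. Join them by a path in this locus. By convexity, we can choose K\"ahler forms in the above class on the fibers over the path, varying smoothly from $\eta_1$ to $\eta_2$. Moser's theorem gives a symplectomorphism between the two end fibers which respects $H$ and each $\epsilon_i$. This is $\varphi$.
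\end{proof}

\section{The Main Theorem}\label{section_main}

In this section we construct $M_d$ and prove Theorem \ref{theorem_main}, assuming Theorem \ref{theorem_restriction}.

Let $B\subset S$ be the intersection of $S$ with a general member of $|2S|$. It is a smooth curve, and it is connected because $\nu^2=d^3-3>0$. Let $\pi\colon P_1\to P$ be the blowup along $B$, with exceptional divisor $E_B$. The strict transform $S_1=\pi^*S-E_B$ is isomorphic to $S$, and its normal bundle has class $-\nu$. The class $2\pi^*S-E_B$ is base point free, $\pi$-ample and trivial on $S_1$. Therefore
\[
A_1=\pi^*A+2\pi^*S-E_B=\pi^*(A+S)+S_1
\]
is ample on $P_1$ and restricts to $A|_S$ on $S_1$. Let $P_2$ be a second copy of $P$, containing $S_2=S$.

Choose K\"ahler forms in the classes $A_1$ on $P_1$ and $A$ on $P_2$. Lemma \ref{lemma_twist} gives a symplectomorphism $\varphi\colon S_1\to S_2$. Since $\varphi^*\nu=\nu$, the two normal bundles are opposite under $\varphi$. Remove tubular neighborhoods of $S_1$ and $S_2$, and glue the boundary circle bundles by a map covering $\varphi$. Call the result $M_d$. Collapsing these circles gives a map
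\[
c\colon M_d\to P_0=P_1\cup_\varphi P_2 .
\]
Since $H^1(S;\R)=0$, a class in $H^2(P_0;\R)$ is the same as a pair $(x_1,x_2)$ with $x_1|_{S_1}=\varphi^*(x_2|_{S_2})$. By Gompf's theorem \cite[Theorem 1.4]{gompf}, $M_d$ has a symplectic form in the class $c^*(A_1,A)$.

\begin{prop}\label{prop_M}
The symplectic manifold $M_d$ is simply connected. Its cup form is the form $F$ of Definition \ref{defn_F}, and its symplectic class is Lorentzian. Moreover, $b_3(M_d)\to\infty$ as $d\to\infty$.
\end{prop}
\begin{proof}
Each $P_i$ is simply connected and contains a sphere meeting $S_i$ transversally in one point. In $P_1$ take a fiber of $E_B$, and in $P_2$ take a general line in the strict transform of an exceptional plane. Hence each $P_i\setminus S_i$ is simply connected, and so is $M_d$.

All cohomology below has real coefficients. Restriction to $S$ is injective on $H^2(P)$. Its image is invariant under $\varphi^*$ and contains the image of $H^2(P_1)$. Therefore $H^2(P_0)\cong H^2(P_1)$ has dimension $8$. The Leray spectral sequence of $c$ gives an exact sequence
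\[
0=H^1(M_d)\to H^0(S)\to H^2(P_0)\overset{c^*}{\longrightarrow}H^2(M_d)\to H^1(S)=0 .
\]
So $b_2(M_d)=7$.

For $x\in V$, let $x'$ be obtained from $x$ by replacing each coordinate $a_j$ by $a_{j+1}$. Then $(\pi^*x,x')\in H^2(P_0)$, and by (\ref{eq_FP})
\[
\bigl(c^*(\pi^*x,x')\bigr)^3=F_P(x)+F_P(x')=F(x).
\]
By the last assertion of Lemma \ref{lemma_singular}, the map $x\mapsto c^*(\pi^*x,x')$ is injective. It therefore identifies $V$ with $H^2(M_d)$, and $F$ with the cup form.

For any two classes $(x_1,x_2)$ and $(z_1,z_2)$ in $H^2(P_0)$ we have $S_1x_1z_1-S_2x_2z_2=0$. Using Lemma \ref{lemma_singular} again, we get $c^*(S_1,-S_2)=0$. Thus the symplectic class corresponds to $\xi=A+S\in V$. This class is ample on $P$ and satisfies $\xi'=\xi$. The form $F_P(\xi,\cdot,\cdot)$ has signature $(1,6)$. The $h$-axis is positive for it and orthogonal to $\{h=0\}$, so it is negative definite on $\{h=0\}$. The same then holds for
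\[
F(\xi,x,x)=F_P(\xi,x,x)+F_P(\xi,x',x').
\]
Since $F(\xi)=2F_P(\xi)>0$, the class $\xi$ is Lorentzian.

Finally, $\chi(P)=16$ and $\chi(M_d)=2\chi(P)+\chi(B)-2\chi(S)$. Hence
\[
b_3(M_d)=2\chi(S)-\chi(B)-16,
\]
which tends to infinity with $d$.
\end{proof}

We will prove (4), (5) and (6) of Theorem \ref{theorem_main} together. Let $X$ be a compact K\"ahler manifold of dimension $n=k+3$. We say that $X$ \emph{contains $F$ as a factor} if there is a decomposition $H^2(X;\R)=V\oplus W$ such that
\begin{equation}\label{eq_factor}
(x+w)^n=\binom n3F(x)\,g(w)\qquad(x\in V,\ w\in W)
\end{equation}
for some form $g$ of degree $k$ on $W$. Polarizing, we have
\[
x_1x_2x_3\,w_1\cdots w_k=F(x_1,x_2,x_3)\,g(w_1,\dots,w_k),
\]
and a product of $n$ classes from $V$ and $W$ vanishes unless exactly three come from $V$.

\begin{lemma}\label{lemma_split}
If $X$ contains $F$ as a factor, then $V$ and $W$ are sub-Hodge structures, and $V\subseteq H^{1,1}(X)$.
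\end{lemma}
\begin{proof}
The circle action preserves the polynomial (\ref{eq_factor}). Since $S^1$ is connected, it preserves the irreducible factor $F(x)$ up to a real character, which must be trivial. So it preserves both $F(x)$ and $g(w)$, viewed as polynomials on $V\oplus W$.

The directions along which $F(x)$ is constant form the subspace $W$, by Lemma \ref{lemma_singular}. The directions along which $g(w)$ is constant form the subspace $V$, because the hard Lefschetz theorem shows that (\ref{eq_factor}) is constant along no direction. Hence $V$ and $W$ are invariant. Now apply Lemmas \ref{lemma_circle} and \ref{lemma_singular} to $V$.
\end{proof}

\begin{prop}\label{prop_nonprojective}
No smooth projective variety $X$ contains $F$ as a factor with $V\subseteq N(X)$.
\end{prop}
\begin{proof}
Suppose $X$ does. Choose a rational ample class $\omega=u+b$, with $u\in V$ and $b\in W$. Then $F(u)g(b)>0$. After multiplying the coordinates of $V$ by a nonzero constant, we may assume that $g(b)=1$ and $F(u)>0$.

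For $\alpha=x+w\in N(X)$, put
\[
\eta=\frac{F(x,u,u)}{F(u)},\qquad z=k\,g(w,b,\dots,b),\qquad\tilde\alpha=x+zu\in V,
\]
where $z=0$ if $k=0$. Note that $\tilde\omega=(k+1)u$, and that $\tilde v=v$ for $v\in V$. Expanding the powers of $\omega$, we find
\begin{align}
\Phi(\alpha,v,v')&=F(\tilde\alpha,v,v')\qquad(v,v'\in V),\label{eq_one}\\
\Phi(\alpha,\omega,\omega)&=\tfrac16(k+1)(k+2)(3\eta+z)F(u),\label{eq_two}\\
\Phi(\alpha,\alpha,\omega)&=(k+1)\bigl(F(x,x,u)+\eta zF(u)\bigr)+\tbinom{k+1}{3}F(u)\,g(w,w,b,\dots,b).\label{eq_three}
\end{align}
The last term is absent if $k\leq1$.

By (\ref{eq_one}) and Lemma \ref{lemma_halfspace},
\begin{equation}\label{eq_upper}
L_1(\tilde\alpha)\geq0\quad\text{for all }\alpha\in\I .
\end{equation}
The same lemma, applied to $\tilde\omega$, gives $G(u)\leq0$.

Now let $\alpha\in\I_+$. We first bound $F(\tilde\alpha,u,u)$ from below. The form $\Phi(\omega,\cdot,\cdot)$ has one positive eigenvalue. Applying (\ref{eq_CS}) to its restrictions to $V$ and to $W\cap N(X)$, we get
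\[
F(x,x,u)\leq\eta^2F(u),\qquad g(w,w,b,\dots,b)\leq z^2/k^2\quad(k\geq2).
\]
Hence (\ref{eq_three}) gives
\[
0\leq6\eta^2+6\eta z+z^2=(3\eta+z)^2-3\eta^2 .
\]
By (\ref{eq_two}) we have $3\eta+z>0$, so $\eta\leq(3\eta+z)/\sqrt3$. Since $2/\sqrt3<7/6$, it follows that
\[
\eta+z=(3\eta+z)-2\eta>-\tfrac16(3\eta+z).
\]
As $F(\tilde\alpha,u,u)=(\eta+z)F(u)$, equation (\ref{eq_two}) yields
\begin{equation}\label{eq_lower}
(k+1)^2F(\tilde\alpha,u,u)>-\Phi(\alpha,\omega,\omega).
\end{equation}

Let $\bar u\in V$ be obtained from $u$ by keeping the coordinate $h$ and changing the signs of the other six. Because $F=2h^3+G$, we have $F(\cdot,\bar u,\bar u)=F(\cdot,u,u)$. Therefore $\Phi(\omega,\bar u,\bar u)=(k+1)F(u)>0$. Also, $\Phi(\bar u,\omega,\omega)$ is a positive multiple of
\[
F(\bar u,u,u)=F(u)-2G(u)>0 .
\]
So $\bar u$ lies in the forward cone of $\Phi(\omega,\cdot,\cdot)$. The class $\alpha$ lies there too, and thus $\Phi(\alpha,\omega,\bar u)\geq0$.

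Consider the path $D_s=\omega+s(k+1)\bar u$ for $0\leq s\leq1$. By (\ref{eq_one}) and (\ref{eq_lower}),
\[
\Phi(\alpha,D_s,D_s)=\Phi(\alpha,\omega,\omega)+2s(k+1)\Phi(\alpha,\omega,\bar u)+s^2(k+1)^2F(\tilde\alpha,u,u)>0
\]
for every $\alpha\in\I_+$. By Theorem \ref{theorem_restriction}, $D_1$ is in the interior of the convex hull of $\I$. The linear function $\alpha\mapsto L_1(\tilde\alpha)$ is nonzero, so (\ref{eq_upper}) forces $L_1(\tilde D_1)>0$. However, $\tilde D_1=(k+1)(u+\bar u)$ lies on the $h$-axis, where $L_1=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_main}]
Properties (1), (2) and (3) follow from Proposition \ref{prop_M} and Lemma \ref{lemma_HR}.

Suppose $X$ is a compact K\"ahler manifold contradicting (4) or (5). Then $X$ contains $F$ as a factor with $\dim W\leq1$. By Lemma \ref{lemma_split}, the whole of $H^2(X;\R)$ has type $(1,1)$. So $X$ is projective by Kodaira's theorem, and $N(X)=H^2(X;\R)$. This contradicts Proposition \ref{prop_nonprojective}.

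For (6), suppose $M_d\times Y$ is homotopy equivalent to a smooth projective variety $X$ of dimension $n$. The K\"unneth formula gives an isomorphism of algebras
\[
H^*(X;\Q)\cong H^*(M_d;\Q)\otimes H^*(Y;\Q),
\]
and the top degree of $H^*(Y;\Q)$ is $2n-6$. Since $H^1(M_d;\Q)=0$, the variety $X$ contains $F$ as a factor, with $V=H^2(M_d;\R)$ defined over $\Q$. Lemma \ref{lemma_split} and the Lefschetz theorem on $(1,1)$-classes give $V\subseteq N(X)$. This again contradicts Proposition \ref{prop_nonprojective}.
\end{proof}

\section{An Open Set of Excluded Forms}\label{section_open}

In this section we deduce Theorem \ref{theorem_open} and Corollary \ref{cor_inequality} from Theorem \ref{theorem_restriction}. Let $K$ be the cone of positive semidefinite symmetric $3\times3$ matrices, and fix $c>0$. We have
\begin{equation}\label{eq_hessian}
F_c(\alpha,v,v)=\tfrac13\tr(\alpha\adj v)+c\,(\tr\alpha)(\tr v)^2 ,
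\end{equation}
where $\adj v$ is the adjugate matrix.

\begin{lemma}\label{lemma_det}
The form $F_c$ has the following properties.
\begin{enumerate}
\item The identity matrix $I$ is Lorentzian.
\item If $F_c(\alpha,\cdot,\cdot)$ has at most one positive eigenvalue, then $\alpha\in K$.
\item $F_c(x,y,z)>0$ for all nonzero $x,y,z\in K$.
\item $F_c$ satisfies the hypotheses of Lemma \ref{lemma_circle}.
\end{enumerate}
\end{lemma}
\begin{proof}
(1). We have $F_c(I)>0$. For traceless $v$, we have $F_c(I,I,v)=0$ and $F_c(I,v,v)=-\frac16\tr(v^2)$.

(2). Since $F_c$ is invariant under orthogonal conjugation, we may assume that $\alpha$ is diagonal, with smallest entry $\alpha_1$ in the first position. For
\[
v=\begin{bmatrix}0&0&0\\0&s&r\\0&r&-s\end{bmatrix},
\]
formula (\ref{eq_hessian}) gives $F_c(\alpha,v,v)=-\frac13\alpha_1(s^2+r^2)$. Hence $\alpha_1\geq0$.

(3). The polarization of $\det$ is nonnegative on $K$. Indeed, on three matrices $v_iv_i^{T}$ of rank one it equals $\frac16\det(v_1,v_2,v_3)^2$. The trace is positive on $K\setminus\{0\}$.

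(4). A singular point $\sigma$ satisfies $\adj\sigma=-3c(\tr\sigma)^2I$. If $\tr\sigma\neq0$, then $\sigma$ is a scalar matrix and $1+27c=0$, which is false. So $\tr\sigma=0$ and $\sigma$ has rank one. Thus $\sigma=vv^T$ with $v^Tv=0$. These points form a rational normal quartic, which contains no line. By (\ref{eq_hessian}), $F_c(\sigma,x,x)$ is a nonzero multiple of the determinant of the form $x$ restricted to the plane $\{w\mid v^Tw=0\}$. As a quadratic form in $x$, this has rank $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_open}]
By Lemma \ref{lemma_det} (3) and compactness, there is a closed convex cone $K'$, containing no line and containing $K\setminus\{0\}$ in its interior, such that $F_c$ is positive on all triples of nonzero elements of $K'$. Let $F'$ be sufficiently close to $F_c$. Then $I$ is Lorentzian for $F'$, and $F'$ is positive on the same triples. Having at most one positive eigenvalue is a closed condition. So by Lemma \ref{lemma_det} (2) and compactness of the unit sphere, every $\alpha$ for which $F'(\alpha,\cdot,\cdot)$ has at most one positive eigenvalue lies in $K'$.

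Suppose that $F'$ is either $F_c$ or nonsingular, and that it is the cup form of a compact K\"ahler threefold $X$. By Lemma \ref{lemma_circle}, $H^2(X;\R)$ has type $(1,1)$. Thus $X$ is projective and $N(X)=H^2(X;\R)$. For a rational ample class $\omega$ we have $\omega\in\I\subseteq K'$. Let $D_s$ be a segment from $\omega$ to a nonzero boundary point of $K'$. It stays in $K'\setminus\{0\}$, so $F'(\alpha,D_s,D_s)>0$ for all $\alpha\in\I$. Theorem \ref{theorem_restriction} puts $D_1$ in the interior of $K'$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_inequality}]
Up to a positive factor, an element of $\I$ has the form $\alpha=\omega+y$ with $y$ primitive. Let $z$ be a primitive unit vector orthogonal to $y$. Then $\Phi(\alpha,\omega,\omega)=1$ and $\Phi(\alpha,\omega,z)=0$. By (\ref{eq_CS}),
\[
0\geq\Phi(\alpha,z,z)=-1+C(y,z,z).
\]
Maximizing over $z$ gives $|y|\leq1/\lambda$.

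Take a primitive $y'$ with $|y'|=1/\lambda$. Then $\omega+y'$ is not in the interior of the convex hull of $\I$. By Theorem \ref{theorem_restriction}, there are $s\in[0,1]$ and $\alpha=\omega+y\in\I_+$ such that
\begin{align*}
0\geq\Phi(\alpha,\omega+sy',\omega+sy')&=1-2s\langle y,y'\rangle-s^2|y'|^2+s^2C(y,y',y')\\
&\geq1-\frac3{\lambda^2}-\frac{\|C\|}{\lambda^3}.\qedhere
\end{align*}
\end{proof}

\begin{rmk}
It is essential to use the whole of $N(X)$. Every cubic form with a Lorentzian class is the restriction of the cup form of a projective threefold to a subspace containing an ample class. Hence our restriction cannot follow from inequalities that hold on all such subspaces.

To see this, write the form as $h^3-3h|y|^2+C(y)$. Choose linear forms $m_i(y)$ with $\sum m_i=0$ and $\sum m_i^3=-C$. This is possible because the cubics $(l+l')^3-l^3-l'^3$, with $l,l'$ linear, span all cubics. For small $\varepsilon>0$, adjoin a fixed number of pairs $\pm m$ to the list so that also $\varepsilon\sum m_i^2=|y|^2$. Let $r$ be the length of the list. On the blowup of $\CP^3$ at $r$ points, the class
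\[
(1+r\varepsilon^3)^{1/3}hH-\sum_i(\varepsilon h+m_i(y))E_i
\]
has cube $h^3-3h|y|^2+C(y)$. It is ample at $(h,y)=(1,0)$ when $\varepsilon$ is small.
\end{rmk}

\section{The Pseudoeffective Cone}\label{section_cone}

It remains to prove Theorem \ref{theorem_restriction}. We first recall some facts about a smooth projective threefold $Z$; see \cite{laz}. The \emph{pseudoeffective cone} is the closed convex cone in $N(Z)$ generated by the prime divisors. Its interior consists of the \emph{big} classes and contains the ample classes. The \emph{volume} is a continuous function on $N(Z)$, which is positive exactly on the big classes.

The following statement combines Fujita's approximation theorem with the orthogonality theorem of Boucksom, Demailly, P\u{a}un and Peternell.

\begin{theorem}[{\cite[Theorem 4.1]{BDPP}, \cite[Theorems 11.4.4 and 11.4.21]{laz}}]\label{theorem_BDPP}
Let $D$ be a big rational class on $Z$ and let $\delta>0$. There are a smooth projective threefold $Z'$, a birational morphism $\pi\colon Z'\to Z$, an ample $\Q$-divisor $A$ and an effective $\Q$-divisor $E$ on $Z'$ such that
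\[
\pi^*D=A+E,\qquad\vol(D)-\delta\leq A^3\leq\vol(D),\qquad A^2\cdot E\leq\delta .
\]
\end{theorem}

Fix an integral ample class $\omega$ on $Z$, and define $\I$ and $\I_+$ as in the introduction.

\begin{lemma}\label{lemma_primes}
Every prime divisor on $Z$ belongs to $\I$. If $\pi\colon Z'\to Z$ is birational and $A$ is an ample $\Q$-divisor on $Z'$, then $\pi_*A\in\I_+$.
\end{lemma}
\begin{proof}
Let $S$ be a prime divisor and $\rho\colon\tilde S\to Z$ a resolution of $S$. Then $S\cdot x^2=(\rho^*x)^2$ for $x\in N(Z)$. By the Hodge index theorem on $\tilde S$, this form has at most one positive eigenvalue. Also $S\cdot\omega^2>0$.

Two general members of a very ample multiple of $A$ push forward to distinct prime divisors. Their intersection is an effective $1$-cycle. Hence $\pi_*A\in\I$ and $(\pi_*A)^2\cdot\omega\geq0$.
\end{proof}

\begin{prop}\label{prop_boundary}
If $D$ lies on the boundary of the pseudoeffective cone of $Z$, then $\alpha\cdot D^2\leq0$ for some $\alpha\in\I_+$.
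\end{prop}
\begin{proof}
Choose big rational classes $D_i$ converging to $D$. Their volumes $v_i$ are positive and tend to $0$. Apply Theorem \ref{theorem_BDPP} to $D_i$ with $\delta=v_i/2$. We obtain $\pi_i^*D_i=A_i+E_i$ with
\[
A_i^3\geq\tfrac12v_i,\qquad A_i^2\cdot\pi_i^*D_i=A_i^3+A_i^2\cdot E_i\leq\tfrac32v_i .
\]
Put $\beta_i=\pi_{i*}A_i$. The form $x\mapsto A_i\cdot x^2$ has one positive eigenvalue. By (\ref{eq_CS}) and the projection formula,
\[
\beta_i\cdot D_i^2=A_i\cdot(\pi_i^*D_i)^2\leq\frac{(A_i^2\cdot\pi_i^*D_i)^2}{A_i^3}\leq\tfrac92v_i .
\]
On the other hand, the Khovanskii--Teissier inequality \cite[Theorem 1.6.1]{laz} for the nef classes $A_i$ and $\pi_i^*\omega$ gives
\[
\beta_i\cdot\omega^2=A_i\cdot(\pi_i^*\omega)^2\geq(A_i^3)^{1/3}(\omega^3)^{2/3}\geq(v_i/2)^{1/3}.
\]
Let $\alpha_i=\beta_i/(\beta_i\cdot\omega^2)$. Then $\alpha_i\cdot D_i^2\leq6v_i^{2/3}$, and this bound tends to $0$.

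By Lemma \ref{lemma_primes}, the $\alpha_i$ lie in $\{\alpha\in\I_+\mid\alpha\cdot\omega^2=1\}$. This set is closed. It is also bounded, because $x\mapsto\omega\cdot x^2$ is negative definite on the primitive classes. Any limit point $\alpha$ of the $\alpha_i$ therefore belongs to $\I_+$ and satisfies $\alpha\cdot D^2\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_restriction}]
Let $Z\subseteq X$ be a smooth threefold cut out by $n-3$ general members of a very ample multiple of $\omega$. By the Lefschetz hyperplane theorem, restriction is an isomorphism of Hodge structures $H^2(X;\Q)\to H^2(Z;\Q)$. Hence $N(X)=N(Z)$, and $\Phi$ is a positive multiple of the intersection form of $Z$. So the cones $\I$ and $\I_+$ are the same for $X$ and $Z$.

The path $D_s$ starts at an ample class. By the hypothesis and Proposition \ref{prop_boundary}, it never meets the boundary of the pseudoeffective cone of $Z$. Thus $D_1$ is in the interior of this cone. By Lemma \ref{lemma_primes}, the cone is contained in the closure of the convex hull of $\I$. A convex set and its closure have the same interior, so the theorem follows.
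\end{proof}

The examples of \cite{QW} carry more geometric structure than ours, and remain nonk\"ahler, rather than only nonprojective, after multiplication by any space. This suggests the following question.

\begin{question}
Is there a simply connected $6$-manifold $M$, Calabi--Yau both as a complex and as a symplectic manifold, which satisfies (2), (3) and (4) of Theorem \ref{theorem_main}, and such that no product $M\times Y$ is homotopy equivalent to a compact K\"ahler manifold?
\end{question}

\end{document}
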